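# Exact multiplicity and stability of normalized solutions for Schrödinger equations with mixed focusing powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $-\Delta u+\lambda u=\mu u^{q-1}+u^{p-1}$ in $\mathbb R^N$, where $N\ge2$, $\mu>0$, $2<q<2+4/N<p$, and $p$ is at most the Sobolev exponent. We prove that there is a threshold $m_*$ such that the number of positive solutions of mass $m$, up to translations, is exactly two for $m<m_*$, one for $m=m_*$, and zero for $m>m_*$. We also determine the orbital stability of every positive standing wave. The results extend to sums of several powers. The proof does not use uniqueness at fixed frequency, which is false in general.

## 1. Introduction

We study

$$-\Delta u+\lambda u=f(u),\qquad u\in H^1(\mathbb R^N),\qquad M(u):=\int_{\mathbb R^N}|u|^2=m,\tag{1}$$

where $N\ge2$, the mass $m>0$ is given, and $\lambda\in\mathbb R$ is unknown. Throughout,

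$$f(u)=\sum_{i=1}^k c_i|u|^{p_i-2}u,\qquad c_i>0,\qquad 2<p_1<\dots<p_k,\qquad p_1<2+\tfrac4N<p_k,\tag{2}$$

and $p_k\le 2^*=2N/(N-2)$ if $N\ge3$. Solutions are the critical points on $\{M=m\}$ of

$$E(u)=\int_{\mathbb R^N}\Big(\frac12|\nabla u|^2-\sum_i\frac{c_i}{p_i}|u|^{p_i}\Big).$$

They give standing waves $e^{i\lambda t}u$ of $i\psi_t+\Delta\psi+f(\psi)=0$.

### Previous results

For two powers and small mass, Soave [16, 17] found a local minimizer and, when $p_2<2^*$, a mountain-pass solution. In the Sobolev-critical case, the second solution is due to Jeanjean–Le [9] and Wei–Wu [18], and stability of the set of minimizers is due to Jeanjean–Jendrej–Le–Visciglia [8]. Bieganowski, d'Avenia and Schino [1] extended the small-mass theory to general nonlinearities, with sums of powers as a main example. Nonexistence for large mass was obtained by Jeanjean–Zhang–Zhong [10] and Wei–Wu [19]. These results give neither the number of solutions nor a single threshold separating existence from nonexistence.

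For two powers in dimension one, stability is completely understood through explicit integrals; see [11] and its references. In higher dimensions, stability was known for small frequencies, and instability under sufficient conditions that cover large frequencies; see [4].

One obstacle is that positive solutions need not be unique at fixed $\lambda$. Dávila, del Pino and Guerra [3] found three of them in $\mathbb R^3$. Song and Zou [15] recently proved fixed-frequency uniqueness for two Sobolev-subcritical powers when $N\ge5$, and for some exponents when $N\le4$. They also proved fixed-mass uniqueness when both exponents are at most $2+4/N$, which excludes the mixed case (2). Luo [13] studies two powers of opposite signs in $\mathbb R^3$.

### New results

Our first theorem assumes

$$N(p_k-2)\le 2p_i\qquad\text{whenever }p_i>2+\tfrac4N .\tag{3}$$

If only one exponent exceeds $2+4/N$, then (3) holds automatically. In particular, **it holds for every mixed two-power problem, including the Sobolev-critical one.**

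**Theorem A.** *Assume (2) and (3). There is $m_*\in(0,\infty)$ with the following properties.*

1. *Up to translations, (1) has exactly two positive solutions $u_m^-,u_m^+$ if $0<m<m_*$, exactly one positive solution $u_*$ if $m=m_*$, and none if $m>m_*$.*
2. *The positive radial solutions form a single $C^1$ curve. The only critical point of the mass on this curve is a nondegenerate maximum at $u_*$. As constrained critical points among real radial functions, $u_m^-$ and $u_m^+$ are nondegenerate, with Morse indices $0$ and $1$.*
3. *Every $u_m^-$ is orbitally stable. Every $u_m^+$ is orbitally unstable, and so is $u_*$.*

The classification of local minimizers does not need (3).

**Theorem B.** *Assume (2). There is $m_*\in(0,\infty)$ such that, up to translations and constant phases, $E$ has exactly one local minimizer $u_m^-$ on $\{v\in H^1(\mathbb R^N;\mathbb C):M(v)=m\}$ if $m<m_*$, and none if $m\ge m_*$. This minimizer is positive, radially decreasing and orbitally stable. Its frequency increases strictly from $0$ to a finite value $\lambda_*$ as $m$ increases from $0$ to $m_*$.*

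Under (3), the objects $m_*$ and $u_m^-$ in the two theorems coincide. I do not know whether (3) can be weakened.

For the nonlinearities (2), the stable sets of minimizers in [1, 8, 16] are therefore single orbits. Also, whenever a two-power problem has a unique positive solution at each frequency, for instance when $N\ge5$ and $p_2<2^*$ [15], that solution is stable if and only if $\lambda<\lambda_*$.

### Method

We show that the solution set turns in the same direction at every degenerate point. This strategy is classical in exact multiplicity problems on balls, notably in work of Korman, Li, Ouyang and Shi. It requires two new estimates here.

The first is a bound on the constrained Morse index of every positive solution (Proposition 5). It follows from a weighted variance inequality whose constant matches the Sobolev exponent.

The second is the sign of the third variation at a degenerate solution (Proposition 7). We compute it by transporting the density $u^2$ under $r\mapsto r/(1+t\zeta(r))$. For decreasing $\zeta$, the cubic term of the kinetic energy along this path has a sign.

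## 2. Preliminaries

Put

$$s_i=\frac{p_i-2}{2},\qquad \delta_i=Ns_i-2,\qquad \beta_i=2-(N-2)s_i .$$

Then $\delta_1<0<\delta_k$ and $\beta_i\ge0$. Moreover $\beta_i>0$ if $\delta_i\le0$. For a positive solution, write

$$\rho=u^2,\qquad F_i=\frac{c_i}{p_i}u^{p_i},\qquad P_i=s_iF_i,\qquad P=\sum_iP_i .$$

The Nehari and Pohozaev identities give

$$\int|\nabla u|^2=N\int P,\qquad \lambda M(u)=\sum_i\beta_i\int F_i .\tag{4}$$

Thus $\lambda>0$. By elliptic regularity and [5], $u$ is smooth and, after translation, radial with $u'<0$ for $r>0$. It decays exponentially, and $-u'/u\to\sqrt\lambda$.

Let $X=H^1_{\rm rad}(\mathbb R^N;\mathbb R)$, and let $\mathcal S\subset X\times(0,\infty)$ be the set of positive radial solutions $(u,\lambda)$ of all masses. For radial functions we drop the factor $|S^{N-1}|$ and write $\int g=\int_0^\infty g\,r^{N-1}dr$. Integrals with an explicit differential have their usual meaning. The symbols $\perp$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$.

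Set $D=r\,d/dr$ and

$$\theta=-\frac{Du}{u},\qquad A=N-2\theta,\qquad \gamma=\frac{f(u)}u-\lambda,\qquad \Phi=f'(u)-\frac{f(u)}u,$$

$$\pi_i=-DP_i=s_ic_i\theta u^{p_i},\qquad \kappa=\sum_i\delta_i\pi_i .$$

For $r>0$, the functions $\pi_i$ and $\Phi$ are positive, and $\Phi$ is strictly decreasing. Direct calculation gives

$$D(r^N\rho)=Ar^N\rho,\qquad \rho D\gamma=-2\sum_i\pi_i,\qquad \rho D\Phi=-4\sum_is_i\pi_i .\tag{5}$$

Let $L=-\Delta+\lambda-f'(u)$ act on radial functions, and let $Q$ be its quadratic form. Then

$$Lu=-\Phi u,\qquad L(Du)=2\gamma u,\qquad Lu'=-\frac{N-1}{r^2}u',\tag{6}$$

$$Q(u\eta,u\tilde\eta)=\int\rho\,(\eta'\tilde\eta'-\Phi\eta\tilde\eta).\tag{7}$$

The *index* of $u$ is the Morse index of $Q$ on $u^\perp\subset X$. We call $u$ *degenerate* if $Lw\in\mathbb Ru$ for some nonzero $w\in u^\perp$. A *fold* is a degenerate solution of index $0$.

The first inequality in the next lemma also appears in [15] for two powers.

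**Lemma 1.** *Every solution in $\mathcal S$ satisfies, for $r>0$,*

$$\frac{\rho D\theta}{r^2}>2P,\qquad \theta\ge \frac{r^2P}{\rho},\qquad u\le Cr^{-1/s_i}\quad(1\le i\le k),\tag{8}$$

*where $C$ depends only on $f$. If $N=2$, then also*

$$\frac{\rho D\theta}{r^2}\ge\sum_i\Big(2+\frac1{1+s_i}\Big)P_i.\tag{9}$$

*Proof.* Let $\mathcal E=\frac12u'^2+\sum F_i-\frac\lambda2\rho$. Since $D\theta=\theta^2-(N-2)\theta+r^2\gamma$, the Pohozaev function satisfies

$$\mathcal P:=r^N\mathcal E+\frac{N-2}2r^{N-1}uu'=\frac12r^{N-2}\rho D\theta-r^NP,\qquad \mathcal P'=r^{N-1}\rho\Big(\sum_i\beta_i\frac{F_i}\rho-\lambda\Big).$$

The last bracket is strictly decreasing, and $\mathcal P$ vanishes at $0$ and $\infty$. Hence $\mathcal P>0$, which is the first inequality.

Integrating $\theta'>2rP/\rho$ gives the second, because $P/\rho$ decreases. The second implies $(u^{-2s_i})'\ge 2s_i^2c_ir/p_i$, which gives the third.

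If $N=2$, then $\rho D\theta/r^2=2P+2\mathcal E$ and

$$-D\mathcal E=\frac{\rho\theta^2}{r^2}\ge\theta P=-D\sum_i\frac{P_i}{2(1+s_i)} .$$

Integration from $r$ to $\infty$ proves (9). ∎

Let $\mathcal T$ be the space of smooth even functions of $r$ that grow at most polynomially, together with all their derivatives. The equation for $u$ shows that $\log u,\theta\in\mathcal T$. We will use

$$\int_r^\infty\rho\,t^{N-1}dt\le Cr^{N-1}\rho(r)\qquad(r\ge1),\tag{10}$$

which follows from $-u'/u\to\sqrt\lambda$.

**Lemma 2.** *If $w\in X$ and $Lw=-\sigma u$ with $\sigma\in\mathbb R$, then $\eta=w/u$ belongs to $\mathcal T$ and*

$$(r^{N-1}\rho\eta')'=r^{N-1}\rho\,(\sigma-\Phi\eta).\tag{11}$$

*Proof.* Equation (11) follows from (6). Elliptic regularity and comparison give $|w|+|w'|\le C_\varepsilon e^{-(\sqrt\lambda-\varepsilon)r}$ for every small $\varepsilon>0$. Hence $\Phi\eta$ is bounded. Integrating (11) from infinity and using (10) shows that $\eta'$ is bounded. Higher derivatives are controlled by (11). ∎

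## 3. The second variation and the index

For $\zeta\in\mathcal T$, define

$$y=-D\zeta,\qquad \eta=\tfrac12(D+A)\zeta,\qquad w_\zeta=u\eta .$$

Then $w_\zeta\perp u$ by (5). Conversely, if $\eta\in\mathcal T$ and $\int\rho\eta=0$, then $u\eta=w_\zeta$, where

$$\zeta(r)=\frac{2}{r^N\rho(r)}\int_0^r\rho\eta\,t^{N-1}dt .\tag{12}$$

This function belongs to $\mathcal T$ by (10) and the relation $D\zeta=2\eta-A\zeta$. In particular, the functions $w_\zeta$ are dense in $u^\perp$.

For $N=3$, an equivalent form of the next identity was found by Luo [13, §2].

**Lemma 3.** *For $\zeta\in\mathcal T$,*

$$Q(w_\zeta)=H(y)-\int\kappa\zeta^2,\qquad H(y):=\frac14\int\frac\rho{r^2}\Big[(Dy+Ay)^2+(4D\theta-r^2\Phi)y^2\Big].\tag{13}$$

*Proof.* Put $\eta_0=A/2$ and $\hat\eta=\frac12(D+A)(\zeta^2)$. Expanding gives

$$\eta^2-\eta_0\hat\eta=\tfrac14y^2,\qquad (D\eta)^2-D\eta_0\,D\hat\eta=\tfrac14(Dy+Ay)^2+y^2D\theta .$$

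By (7), $Q(w_\zeta)=H(y)+Q(u\eta_0,u\hat\eta)$. By (6), $L(u\eta_0)=(2\gamma-\frac N2\Phi)u$. Integration by parts and (5) now give

$$Q(u\eta_0,u\hat\eta)=-\frac12\int\rho\zeta^2D\Big(2\gamma-\frac N2\Phi\Big)=-\int\kappa\zeta^2 .\qquad∎$$

The bilinear form of $H$ is $H(y,\tilde y)=\int_0^\infty\tilde y\,\mathcal Hy\,\frac{dr}r$, where

$$\mathcal Hy=\tfrac14r^{N-2}\rho\,\big[-(D-2)(D+A)y+(4D\theta-r^2\Phi)y\big].$$

Polarizing (13) and integrating by parts yields

$$D(\mathcal Hy)=r^N\Big(\kappa\zeta-\frac12\rho\,D\frac{Lw_\zeta}{u}\Big).\tag{14}$$

This is an identity between differential operators, so it holds for every smooth even $\zeta$, without growth restrictions. For such $\zeta$, the function $\mathcal Hy$ vanishes at $r=0$.

We apply (14) to

$$Z(r)=\frac1{r^N\rho(r)}\int_0^r\rho\,t^{N-1}dt=\int_0^1\frac{\rho(tr)}{\rho(r)}\,t^{N-1}dt .$$

Put $z=DZ=1-AZ$. By Lemma 1, $\theta$ is strictly increasing and comparable to $r^2$ near $0$. Differentiating the last integral therefore shows that $z>0$ for $r>0$, and that $z$ is comparable to $r^2$ near $0$. Since $w_Z=u/2$, equations (5), (6) and (14) give

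$$\mathcal Hz=R:=\sum_iR_i,\qquad R_i(r)=\int_0^r(s_i-\delta_iZ)\pi_i\,t^{N-1}dt .\tag{15}$$

The mean of $Z$ with respect to $\pi_i$ does not depend on the solution. Indeed, $\int\pi_i=N\int P_i$. Also $\pi_i/\rho=-\frac{1+s_i}{s_i}D(P_i/\rho)$, so integration by parts gives $\int Z\pi_i=\frac{1+s_i}{s_i}\int P_i$. Therefore

$$\bar Z_i:=\frac{\int Z\pi_i}{\int\pi_i}=\frac{1+s_i}{Ns_i},\qquad\text{and}\qquad \delta_j\bar Z_i\le s_j\iff N(p_j-2)\le2p_i .\tag{16}$$

**Lemma 4.** *We have $R>0$ on $(0,\infty)$. If $y$ is locally Lipschitz, and $y,Dy$ are $O(r^2)$ at $0$ and polynomially bounded, then*

$$H(y)\ge\int_0^\infty R\,\frac{y^2}{z}\,\frac{dr}r .\tag{17}$$

*Proof.* If $\delta_i\le0$, then clearly $R_i>0$. If $\delta_i>0$, the factor $s_i-\delta_iZ$ is strictly decreasing. Moreover $R_i(\infty)\ge0$, by (16) with $j=i$ and the Sobolev restriction on $p_i$. Hence $R_i>0$ in this case too.

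Next, the pointwise Picone identity

$$\big((D+A)y\big)^2-(D+A)z\cdot(D+A)\frac{y^2}z=z^2\Big(D\frac yz\Big)^2$$

gives $H(y)\ge H(z,y^2/z)$. Integrate by parts and use (15). The boundary term is $\frac12r^{N-2}\rho\,y^2Z\,D\theta/z$. It vanishes at $0$, and also at infinity because $z\ge Z$ for large $r$. ∎

**Proposition 5.** *Assume (3). Every solution in $\mathcal S$ has index at most one, and every degenerate solution is a fold.*

*Proof.* Let $d\nu=\sum_{\delta_i>0}\delta_i\pi_i\,r^{N-1}dr$, with total mass $|\nu|$. The $\nu$-mean $\bar Z$ of $Z$ is a convex combination of the $\bar Z_i$ with $\delta_i>0$. By (3) and (16), $\delta_j\bar Z\le s_j$ whenever $\delta_j>0$. Hence

$$R(r)\ge\bar R(r):=\int_0^r(\bar Z-Z)\,d\nu=\frac1{|\nu|}\iint_{a<r<b}\big(Z(b)-Z(a)\big)\,d\nu(a)\,d\nu(b).$$

Suppose $\zeta\in\mathcal T$ and $\int\zeta\,d\nu=0$. As in the proof of Chernoff's variance inequality, Cauchy–Schwarz gives

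$$\big(\zeta(a)-\zeta(b)\big)^2\le\big(Z(b)-Z(a)\big)\int_a^b\frac{y^2}z\frac{dr}r .$$

Integrating and using (17), we obtain

$$\int\zeta^2d\nu=\frac1{|\nu|}\iint_{a<b}\big(\zeta(a)-\zeta(b)\big)^2d\nu\,d\nu\le\int_0^\infty\bar R\,\frac{y^2}z\frac{dr}r\le H(y).$$

Thus (13) gives

$$Q(w_\zeta)\ge|\delta_1|\int\pi_1\zeta^2\qquad\text{whenever }\int\zeta\,d\nu=0.\tag{18}$$

By density, the index is at most one.

Now suppose $0\ne w\perp u$ and $Lw\in\mathbb Ru$. By Lemma 2, $w=w_{\zeta_0}$ for some $\zeta_0\in\mathcal T$. Since $Q(w)=0$, (18) forces $\int\zeta_0\,d\nu\ne0$. Given $\zeta\in\mathcal T$, choose $c$ with $\int(\zeta-c\zeta_0)\,d\nu=0$. Then $Q(w_\zeta)=Q(w_\zeta-cw)\ge0$, so the index is zero. ∎

## 4. Every fold is a strict maximum of the mass

Condition (3) is not used in this section or the next.

**Lemma 6.** *At a fold, $L$ is invertible and has Morse index one. The function $w=-L^{-1}u$ is orthogonal to $u$. Writing $w=w_\zeta$, we have*

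$$\zeta>0,\qquad 0\le y\le N\zeta,\qquad \int\kappa\zeta^3\ge0 .\tag{19}$$

*In particular, $\zeta$ and $y$ are bounded.*

*Proof.* **Step 1: monotonicity of $w/u$.** Let $0\ne w=u\eta\perp u$ satisfy $Lw=-\sigma u$. Changing sign, we may assume $\sigma\ge0$. We claim that $\eta'\le0$.

Otherwise, let $I$ be a component of $\{r>0:\eta'>0\}$, and let $c$ be the mean of $\eta$ on $I$ with weight $\rho\Phi r^{N-1}$. Both $\eta$ and $1/\Phi$ increase strictly on $I$, so Chebyshev's integral inequality gives

$$\int_I\rho\,(\eta-c)>0.\tag{20}$$

The function $r^{N-1}\rho\eta'$ vanishes at both ends of $I$. Multiplying (11) by $\eta-c$ gives

$$\int_I\rho\eta'^2=\int_I\rho\Phi(\eta-c)^2-\sigma\int_I\rho(\eta-c).$$

Let $\chi$ be continuous, equal to $\eta$ on $I$, and constant on each side of $I$. Choose $d$ with $\int\rho(\chi-d)=0$. Since the index is zero, (7) yields

$$0\le Q\big(u(\chi-d)\big)=-\sigma\int_I\rho(\eta-c)-(c-d)^2\int_I\rho\Phi-\int_{I^c}\rho\Phi(\chi-d)^2 .$$

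Hence $c=d$, and $\chi=d$ almost everywhere outside $I$. This contradicts (20) and the choice of $d$, proving the claim.

If $\sigma=0$, the claim applies to both $\eta$ and $-\eta$. Then $\eta$ is constant, hence zero, a contradiction. We may therefore normalize $\sigma=1$.

If $Lh=0$, then $\langle h,u\rangle=-\langle h,Lw\rangle=0$, and the case just excluded shows that $h=0$. As $L:X\to X^*$ is Fredholm of index zero, it is invertible. Its Morse index is one because $Q(u)<0$ and $Q\ge0$ on $u^\perp$.

**Step 2: the signs of $\zeta$ and $y$.** The function $\eta$ is nonincreasing and nonconstant, with $\int\rho\eta=0$. Thus $\zeta>0$ by (12). By (14),

$$\mathcal Hy=K(r):=\int_0^r\kappa\zeta\,t^{N-1}dt .$$

Since $y\in\mathcal T$, we have $K(\infty)=0$. The function

$$\frac{\kappa}{\theta u^{2+4/N}}=\sum_i\delta_is_ic_i\,u^{2\delta_i/N}$$

is strictly decreasing in $r$, so $K>0$ on $(0,\infty)$.

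With $y_-=\max(-y,0)$, it follows that $0\le H(y,y_-)=-H(y_-)$. Lemma 4 gives $y_-=0$. Consequently,

$$\int\kappa\zeta^3=2\int_0^\infty K\zeta y\,\frac{dr}r\ge0 .$$

**Step 3: the upper bound on $y$.** We have $N\zeta-y=2(\eta+\theta\zeta)$. It therefore suffices to consider the half-line on which $w<0$. There, (6) gives

$$\Big(r^{N-1}u'^2\,(w/u')'\Big)'=r^{N-1}u'\Big(u-\frac{N-1}{r^2}w\Big)<0 .$$

The differentiated expression tends to zero at infinity, so it is positive. Hence $w/u'$ is positive and increasing on this half-line.

The function $g=r^N\rho\,(\zeta+\eta/\theta)$ tends to zero at infinity, and on the same half-line

$$Dg=-\rho\,D\big(r^{N-1}w/u'\big)<0 .$$

Thus $g>0$ there, as required. ∎

**Proposition 7.** *At a fold, with $w=-L^{-1}u$,*

$$e_3:=\frac12\int w^2-\frac16\int f''(u)w^3<0 .$$

*Moreover, there is a path $v_t\in X$ with $v_0=u$, constant mass, and $E(v_t)=E(u)+e_3t^3+O(t^4)$.*

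*Proof.* **Step 1: the path.** Let $\zeta,y$ be as in Lemma 6. For small $|t|$, the map

$$T_t(r)=\frac r{1+t\zeta(r)},\qquad T_t'=\frac{1+t\zeta+ty}{(1+t\zeta)^2},$$

is a diffeomorphism of $[0,\infty)$. Define $v_t>0$ by

$$v_t(T_t(r))^2=\rho(r)\,\frac{(1+t\zeta)^{N+1}}{1+t\zeta+ty}.$$

A change of variables shows that $M(v_t)=M(u)$. All derivatives of $\log v_t$ in $(t,r)$ are polynomially bounded, uniformly for small $t$, and $v_t\le Ce^{-cr}$. We may thus differentiate under the integral signs below.

We have $v_t=u+tw+t^2w_2+\cdots$, and conservation of mass gives $2\langle u,w_2\rangle=-\int w^2$. Expand $E+\frac\lambda2M$ along this path. The coefficients of $t$ and $t^2$ vanish, because $u$ is a solution and $Q(w)=0$. The coefficient of $t^3$ is

$$\langle Lw,w_2\rangle-\frac16\int f''(u)w^3=e_3 .$$

**Step 2: a second formula for $e_3$.** Put $\tau=t/(1+t\zeta)$, $Y=Dy-y$ and $B=A+1$. Changing variables gives

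$$E(v_t)=\frac18\int\frac\rho{r^2}(1+t\zeta)^2G^2-\sum_i\int F_i\,(1+t\zeta)^{Ns_i}(1+\tau y)^{-s_i},$$

where

$$G=N+1-\frac B{1+\tau y}+\frac{\tau Y}{(1+\tau y)^2}.$$

For $j\le2$, the expression $(1+t\zeta)^2\tau^j$ is a polynomial of degree at most two in $t$. Therefore the coefficient of $t^3$ in $(1+t\zeta)^2G^2$ equals the coefficient of $\tau^3$ in $G^2$, namely

$$\big(2(N+1)-4B\big)\big(By^3+3y^2Y\big)-4yY^2 .$$

By (5), $r^{N-2}\rho\,(By^3+3y^2Y)=D(r^{N-2}\rho y^3)$. Also $DB=-2D\theta$. After integration by parts, the first product is thus replaced by $-8y^3D\theta$.

For the potential terms, use

$$(1+t\zeta)^{Ns}(1+\tau y)^{-s}=\sum_{j\ge0}\binom{-s}{j}t^jy^j(1+t\zeta)^{Ns-j}.$$

Collecting the coefficients of $t^3$, we obtain

$$\begin{aligned}-6e_3={}&\int\frac\rho{r^2}\big(3yY^2+6y^3D\theta\big)\\&+\sum_i\int P_i\Big[\delta_i(\delta_i+1)(N\zeta^3-3\zeta^2y)+3\delta_i(1+s_i)\zeta y^2-(1+s_i)(2+s_i)y^3\Big].\end{aligned}\tag{21}$$

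**Step 3: the sign.** Integration by parts gives

$$\int P_i(N\zeta^3-3\zeta^2y)=\int\pi_i\zeta^3>0.\tag{22}$$

Split $\delta_i(\delta_i+1)=\delta_i^2+\delta_i$ in (21). The second part contributes $\int\kappa\zeta^3\ge0$. Using $y\ge0$ and Lemma 1, we find $-6e_3\ge\sum_iJ_i$, where

$$J_i=\int P_i\Big[\delta_i^2(N\zeta^3-3\zeta^2y)+3\delta_i(1+s_i)\zeta y^2+b_iy^3\Big],$$

$$b_i=(2-s_i)(5+s_i)+\begin{cases}0,&N\ge3,\\ 6/(1+s_i),&N=2.\end{cases}$$

We show that every $J_i$ is nonnegative and that $J_k>0$. Drop the subscript $i$.

*Case $\delta\ge0$.* If $s\le2$, then $b\ge0$. If $s>2$, the bound $y\le N\zeta$ gives

$$3\delta(1+s)\zeta\ge3(s-2/N)(1+s)\,y\ge(s-2)(s+5)\,y\ge-by .$$

In either case, (22) yields $J\ge\delta^2\int\pi\zeta^3$. In particular, $J_k>0$.

*Case $\delta=-\epsilon<0$.* Here $0<s<2/N$ and $\epsilon=2-Ns$. With $\xi=y/\zeta\ge0$, the bracket in $J$ equals $\zeta^3h(\xi)$, where

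$$h(\xi)=\epsilon^2(N-3\xi)-3\epsilon(1+s)\xi^2+b\xi^3 .$$

For $N\ge3$, use

$$3\xi\le2+\xi^3,\qquad b-\epsilon^2\ge6+9s-10s^2\ge6 .$$

For $N=2$, use

$$3\xi\le\tfrac32+2\xi^3,\qquad b-2\epsilon^2\ge8+7s-9s^2\ge6,$$

where we estimated $1/(1+s)\ge1-s$. In both cases,

$$h(\xi)\ge\frac{\epsilon^2}2-3\epsilon(1+s)\xi^2+6\xi^3\ge\epsilon^2\Big(\frac12-\frac{\epsilon(1+s)^3}9\Big).$$

Since $\epsilon(1+s)^3\le2(1-s)(1+s)^3\le27/8$, we get $h\ge\epsilon^2/8$. Thus $J>0$, and $e_3<0$ follows. ∎

To describe $\mathcal S$ locally, we apply the implicit function theorem to the $C^1$ map

$$X\times(0,\infty)\ni(u,\lambda)\longmapsto-\Delta u+\lambda u-f(u_+)\in X^*.$$

Its zeros with $u\ne0$ are exactly the points of $\mathcal S$. Near a nondegenerate solution, $\mathcal S$ is a $C^1$ arc parametrized by the mass, on which the index is constant.

Near a solution where $L$ is invertible with Morse index one, $\mathcal S$ is a $C^1$ arc $\lambda\mapsto u_\lambda$. Write $M(\lambda)=M(u_\lambda)$. The derivative $\dot u_\lambda=-L^{-1}u_\lambda$ satisfies $Q(\dot u_\lambda)=-\frac12M'(\lambda)$, and its $Q$-orthogonal complement is $u_\lambda^\perp$. Hence

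$$u_\lambda\text{ is }\begin{cases}\text{nondegenerate of index }0,&M'(\lambda)>0,\\ \text{degenerate},&M'(\lambda)=0,\\ \text{nondegenerate of index }1,&M'(\lambda)<0.\end{cases}\tag{23}$$

**Corollary 8.** *Near a fold $(u,\lambda_0)$, the set $\mathcal S$ is a $C^1$ arc parametrized by $\lambda$, with $M'(\lambda_0)=0$ and $M''(\lambda_0)<0$. Its other points are nondegenerate. They have index $0$ for $\lambda<\lambda_0$ and index $1$ for $\lambda>\lambda_0$.*

*Proof.* By Lemma 6 and (23), it suffices to compute $M''(\lambda_0)$. This needs some care because $f$ need not be $C^2$ at zero.

Elliptic estimates, including the Brezis–Kato estimate if $p_k=2^*$, give $u_\lambda\to u$ uniformly as $\lambda\to\lambda_0$. For small $\varepsilon>0$, comparison outside a fixed ball then gives

$$u_\lambda+|\dot u_\lambda|\le Ce^{-(\sqrt{\lambda_0}-\varepsilon)r},\qquad u_\lambda\ge ce^{-(\sqrt{\lambda_0}+\varepsilon)r},$$

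uniformly for $\lambda$ near $\lambda_0$. Since $p_1>2$, the functions $f''(u_\lambda)\dot u_\lambda$ are uniformly bounded.

By dominated convergence, we may differentiate $L\dot u_\lambda=-u_\lambda$ at $\lambda_0$. This gives $L\ddot u=-2w+f''(u)w^2$. Therefore

$$M''(\lambda_0)=2\int w^2-2\langle w,L\ddot u\rangle=6\int w^2-2\int f''(u)w^3=12e_3<0 .\qquad∎$$

## 5. Compactness and small masses

We use two classical facts, for $c>0$ and $p>2$.

- If $(N-2)p<2N$, then $-\Delta V=cV^{p-1}$ has no positive entire solution [6]. If $N\ge3$ and $p=2^*$, its regular positive radial solutions are the Aubin–Talenti functions, which satisfy $-DV/V\to N-2$.
- If $(N-2)p<2N$, then $-\Delta U+U=cU^{p-1}$ has a unique positive solution in $X$. Its radial linearization is invertible with Morse index one [12].

**Lemma 9.** *The mass is bounded on $\mathcal S$. For every $m_0>0$, the set $\mathcal S\cap\{M\ge m_0\}$ is compact.*

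*Proof.* By Lemma 1, every solution is bounded by $C\min(r^{-1/s_1},r^{-1/s_k})$. This function is in $L^2(\mathbb R^N)$ because $2/s_k<N<2/s_1$. So the mass is bounded.

Let $(u_n,\lambda_n)\in\mathcal S$ have mass at least $m_0$. By Helly's theorem and dominated convergence, a subsequence of $u_n$ converges pointwise on $(0,\infty)$ and in $L^2$ to a nonzero function. Thus $u_n(r_1)\ge c>0$ for some $r_1>0$. By (4), $\lambda_n$ is bounded away from zero.

Put $a_n=u_n(0)$. The equation at the origin gives $\lambda_n\le f(a_n)/a_n$. Suppose that $a_n\to\infty$. A subsequence of $a_n^{-1}u_n(a_n^{-s_k}r)$ then converges in $C^2_{\rm loc}$ to a positive solution of

$$-\Delta V+\omega V=c_kV^{p_k-1},\qquad V(0)=1,\qquad V\le Cr^{-1/s_k},$$

for some $\omega\ge0$. If $\omega>0$, then $V$ decays exponentially. If $\omega=0$, then $p_k=2^*$ and $-DV/V\to N-2=2/s_k$. In either case, there are $r_0$ and $\theta_0>1/s_k$ such that $-DV/V>\theta_0$ at $r_0$.

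Since $-Du_n/u_n$ is increasing, for large $n$ we obtain

$$u_n(r_1)\le a_n\big(r_0a_n^{-s_k}/r_1\big)^{\theta_0}\longrightarrow0,$$

a contradiction.

Thus $a_n$ and $\lambda_n$ are bounded, and $f(u_n)$ converges in $L^2$. It follows that a subsequence of $u_n=(-\Delta+\lambda_n)^{-1}f(u_n)$ converges in $H^2$, with limit in $\mathcal S$. ∎

**Lemma 10.** *For every sufficiently small $m$, there is exactly one solution in $\mathcal S$ with mass $m$ and index $0$. It is nondegenerate, and its frequency tends to zero with $m$.*

*Proof.* Under the scaling $u(r)=\lambda^{1/(2s_1)}W(\sqrt\lambda\,r)$, the equation becomes

$$-\Delta W+W=\sum_ic_i\lambda^{s_i/s_1-1}W^{p_i-1}.$$

Let $U$ be the positive solution with only the first power present. Apply the implicit function theorem, with the other coefficients as parameters. For small $\lambda$, there is a unique solution $W_\lambda$ near $U$ in $X$. Its linearization is invertible with Morse index one, and $\lambda\partial_\lambda W_\lambda\to0$ as $\lambda\to0$.

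Along this curve, the mass $\lambda^{1/s_1-N/2}\|W_\lambda\|_2^2$ tends to zero and has positive derivative for small $\lambda$. By (23), these solutions are nondegenerate of index $0$.

It remains to show that any sequence of index-zero solutions $(u_n,\lambda_n)$ with $M(u_n)\to0$ has a subsequence on this curve. Taking $\zeta=1$ in (13) gives $\sum_i\delta_i\int P_i\le0$. By (4) and the Gagliardo–Nirenberg inequality,

$$\|\nabla u_n\|_2^2\le C\sum_{\delta_i\le0}\int u_n^{p_i}\le C\sum_{\delta_i\le0}\|\nabla u_n\|_2^{Ns_i}M(u_n)^{\beta_i/2}.$$

Here $Ns_i\le2$, so $u_n\to0$ in $H^1$.

We claim that $a_n=u_n(0)\to0$. The equation gives $u_n(r)\ge a_n-f(a_n)r^2/(2N)$. If $a_n$ stayed bounded away from zero along a subsequence, we would have $u_n\ge a_n/2$ on a ball of radius $ca_n^{-s_k}$. Then $\int u_n^{p_k}\ge ca_n^{\beta_k}\ge c'>0$, contradicting $u_n\to0$ in $H^1$.

Now put $V_n(r)=a_n^{-1}u_n(a_n^{-s_1}r)$. These functions are dominated by $\min(1,Cr^{-1/s_1})\in L^2$, and $\lambda_na_n^{-2s_1}$ is bounded. Along a subsequence, $\lambda_na_n^{-2s_1}\to\omega$, and $V_n$ converges to a positive solution of $-\Delta V+\omega V=c_1V^{p_1-1}$. Since $p_1$ is Sobolev-subcritical, $\omega>0$. As in Lemma 9, the convergence holds in $H^2$.

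Thus $\lambda_n\to0$ and $\lambda_n^{-1/(2s_1)}u_n(\cdot/\sqrt{\lambda_n})\to U$ in $X$. Local uniqueness finishes the proof. ∎

## 6. Counting the solutions

A *branch* is a maximal curve of nondegenerate solutions parametrized by the mass $m\in(a,b)$. Every nondegenerate solution lies on a branch. The index is constant on a branch, and two branches that meet coincide.

By Lemma 9, $b<\infty$, and the branch accumulates at a point of $\mathcal S$ as $m\uparrow b$. That point is degenerate, since otherwise the branch could be extended. The same holds as $m\downarrow a$ if $a>0$.

**Index zero.** Limits of index-zero solutions have index zero. For a branch of index zero, these accumulation points are therefore folds. By Corollary 8, a fold cannot be approached from larger masses. Hence $a=0$.

Lemma 10 now shows that there is exactly one branch of index zero. Denote it by $u_m^-$, for $0<m<m_*$. It accumulates at a fold as $m\uparrow m_*$.

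Conversely, by Corollary 8, every fold is the upper endpoint of an arc of nondegenerate index-zero solutions. This arc must lie on the branch $u_m^-$. So there is exactly one fold,

$$u_*=\lim_{m\uparrow m_*}u_m^- .$$

At $u_m^-$, the form $Q$ is positive definite on $u^\perp$ and negative at $u$. Thus $L$ is invertible with Morse index one. By (23) and Lemma 10, the frequency increases strictly from $0$ to the frequency $\lambda_*$ of $u_*$. So far we have not used (3).

**All remaining solutions.** Assume (3). By Proposition 5, $u_*$ is the only degenerate solution, and every remaining solution has index one.

Every branch of index one accumulates at $u_*$ at its upper end. It therefore meets the index-one arc given by Corollary 8. Hence there is exactly one such branch. Its lower endpoint is $a=0$, again because a fold cannot be approached from larger masses. Denote it by $u_m^+$, for $0<m<m_*$.

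This proves parts 1 and 2 of Theorem A.

## 7. Local minimizers and dynamics

We call $u$ *orbitally stable* if, for every $\varepsilon>0$, all solutions starting sufficiently close to $u$ in $H^1$ exist for all positive times and remain within $\varepsilon$ of the orbit $\{e^{i\alpha}u(\cdot-x_0):\alpha\in\mathbb R,\ x_0\in\mathbb R^N\}$.

We use the following local theory. Every $H^1$ datum generates a unique maximal solution, continuous in $H^1$, which conserves $M$ and $E$. The existence time is bounded below on a neighbourhood of each datum. See [2], and [1, §2.2] and [8] for the critical case. By symmetry, the lower bound is uniform near an orbit.

On complex functions we use the real pairing $\langle v,h\rangle=\operatorname{Re}\int v\bar h$. Put $S=E+\frac\lambda2M$. At a positive solution, $S''(u)$ acts as $L$ on real parts. On imaginary parts it acts as

$$L_-=-\Delta+\lambda-f(u)/u,$$

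which is nonnegative with kernel spanned by $u$.

### Stability of $u_m^-$

Since $u'<0$, the decomposition into spherical harmonics shows that $L\ge0$ on the nonradial sectors, with kernel spanned by the $\partial_ju$. On radial functions, $Q$ is positive definite on $u^\perp$. The essential spectra of $L$ and $L_-$ start at $\lambda>0$.

Consequently, $S''(u)$ is coercive on the orthogonal complement of $u,iu,\partial_1u,\dots,\partial_Nu$. By the standard Lyapunov criterion [7, 20], this coercivity implies that $u_m^-$ is a constrained local minimizer, strict modulo symmetries, and is orbitally stable.

### Completion of the proof of Theorem B

Let $v$ be any complex-valued constrained local minimizer, with multiplier $\lambda$. Put $L_v=-\Delta+\lambda-\sum_ic_i|v|^{p_i-2}$. Then $L_vv=0$, and $S''(v)\le L_v$ as quadratic forms.

If $L_v$ were negative at some $h$, it would be negative definite on the real plane $\mathbb Ch$. This plane meets the tangent space of the constraint nontrivially, contradicting minimality. Hence $L_v\ge0$.

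Thus $v$ is a ground state of $L_v$, and so is a constant phase times a positive solution. That solution has index zero. By Section 6, it is a translate of $u_m^-$ or $u_*$. Proposition 7 shows that $u_*$ is not a local minimizer. This proves Theorem B. ∎

### Instability of $u_m^+$ and $u_*$

We use the Lyapunov argument of Ohta [14]. We include it because $E$ need not be $C^3$.

Let $u$ be $u_m^+$ or $u_*$, and work with radial functions. There is a real $\phi\perp u$, with $\|\phi\|_2=1$, such that

$$L\phi=\ell\phi-\sigma u$$

and $S''(u)$ is coercive on $\{u,iu,\phi\}^\perp$. For $u_m^+$, we have $\ell<0$. For $u_*$, we have $\ell=0$, $\sigma=1/\|w\|_2$ and $\phi=\sigma w$.

Consider $v=u+h$ close to $u$ in $H^1$, with

$$M(v)=M(u),\qquad h\perp iu,\qquad S(v)<S(u).\tag{24}$$

Such real functions $v$ exist arbitrarily close to $u$. For $u_m^+$, move along the constraint in the direction $\phi$. For $u_*$, use Proposition 7.

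Put $\tau=\langle h,\phi\rangle$. Since $\langle h,u\rangle=-\frac12\|h\|_2^2$, we can write $h=\tau\phi+h_1+O(\|h\|_{H^1}^2)$ with $h_1\perp u,iu,\phi$. Taylor's formula gives

$$0>S(v)-S(u)\ge\tfrac\ell2\tau^2+c\|h_1\|_{H^1}^2+o(\|h\|_{H^1}^2).$$

Thus $\|h\|_{H^1}\le C|\tau|$. If $\ell=0$, we also get $h=\tau\phi+o(\tau)$ in $H^1$.

Define

$$\Gamma(v)=\langle S'(v),\phi\rangle-\frac{\tau}{\langle v,u\rangle}\langle S'(v),u\rangle .$$

If $\ell<0$, then $\Gamma(v)=\ell\tau+o(\tau)$. If $\ell=0$, then

$$\langle S'(v),u\rangle=-\sigma\tau M(u)+o(\tau),\qquad \langle S'(v),\phi\rangle=\frac{\tau^2}2\Big(\sigma-\int f''(u)\phi^3\Big)+o(\tau^2).$$

The last expansion follows by dominated convergence. Indeed, $h/\tau\to\phi$ in $H^1$, each $u^{p_i-3}\phi$ is bounded by Lemma 2, and

$$|f(u+h)-f(u)-df(u)h|\le C\sum_iu^{p_i-3}|h|^2+C\sum_{p_i>3}|h|^{p_i-1}.$$

So $\Gamma(v)=3\sigma^3e_3\tau^2+o(\tau^2)$ when $\ell=0$. In both cases, every $v$ sufficiently close to $u$ and satisfying (24) obeys

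$$|\Gamma(v)|\ge c\|h\|_{H^1}^2\ge c'\big(S(u)-S(v)\big).\tag{25}$$

Suppose $u$ were stable. Choose a radial datum $\psi_0$ satisfying (24) and sufficiently close to $u$. The solution $\psi$ is global and radial. It remains close to $\{e^{i\alpha}u\}$, since a radial function can be close to $e^{i\alpha}u(\cdot-x_0)$ only if $x_0$ is small.

Let $\alpha(t)=\arg\int\psi(t)u$ and $v(t)=e^{-i\alpha(t)}\psi(t)$. Then $v(t)$ satisfies (24) for all $t\geq 0$, and

$$i\partial_tv=S'(v)+(\dot\alpha-\lambda)v .$$

Pairing with $u$ and using $\langle iv,u\rangle=0$ determines $\dot\alpha-\lambda$. Pairing with $\phi$ then gives

$$\frac d{dt}\langle iv,\phi\rangle=\Gamma(v).$$

The right side is continuous in $t$. By (25) and conservation of $S$, it is bounded away from zero. Hence $\langle iv,\phi\rangle$ is unbounded, contradicting conservation of mass. This completes the proof of Theorem A. ∎
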